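\documentclass[11pt,a4paper]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\VCSP}{VCSP}
\DeclareMathOperator{\feas}{Feas}
\DeclareMathOperator{\opt}{Opt}
\DeclareMathOperator{\CG}{CG}
\DeclareMathOperator{\Split}{Split}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\tup}[1]{\mathbf{#1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{The power of Gomory cuts\\ for general-valued CSPs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine which valued constraint satisfaction problems (VCSPs) are solved
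exactly when boundedly many rounds of cutting planes are applied to a constant
level of the Sherali-Adams or Lasserre hierarchy. They are the problems whose
support clone contains a cyclic operation, that is, precisely those on the
tractable side of the VCSP dichotomy. No complexity assumption is involved.

On the tractable side, one round of Gomory cuts on a Sherali-Adams relaxation is
enough, and the cuts that are needed can be found in polynomial time. This part
builds on theorems of Zhuk and of Kolmogorov, Krokhin, and Rol\'inek. For every
other language and every fixed level of the Lasserre hierarchy, a linear
integrality gap survives $\Omega(n)$ rounds of Gomory cuts and
$\Omega(n/\log n)$ rounds of split cuts, even though the cuts may use all the
lifted variables.
\end{abstract}

\section{Introduction}

A linear programming relaxation of a discrete optimisation problem can be
tightened in two generic ways. One can \emph{lift} it, by introducing variables
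for the joint values of $k$ of the original variables. This gives the hierarchy
of Sherali and Adams~\cite{SA} and, with a semidefinite constraint, that of
Lasserre~\cite{Lasserre}. One can also \emph{cut} it. If $c$ is an integer
vector and $c\cdot x\le b$ holds on the relaxation, then
$c\cdot x\le\lfloor b\rfloor$ holds at its integer points. These are the cuts of
Gomory~\cite{Gomory} and Chv\'atal~\cite{Chvatal}. Split cuts~\cite{CKS} form a
larger family, which includes Gomory's mixed-integer cuts. The two methods can be
combined, and cutting in a lifted space can be stronger than cutting in the
original one~\cite{BDG}.

This paper asks which problems the combination solves to optimality. Our setting
is the valued constraint satisfaction problem $\VCSP(\Gamma)$, in which one
minimises a sum of functions drawn from a fixed finite set $\Gamma$. The
functions have a finite domain and take rational or infinite values, so both hard
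and soft constraints are covered. The complexity of these problems is known.
If the \emph{support clone} of $\Gamma$ contains a cyclic operation, then
$\VCSP(\Gamma)$ is solvable in polynomial time, and otherwise it is
NP-hard~\cite{KO,KKR,Bulatov,Zhuk20}.

Lifting alone stops short of this boundary. Thapper and \v{Z}ivn\'y showed that
constant levels of the Sherali-Adams hierarchy solve exactly the languages that
satisfy the bounded width condition~\cite{TZ}, and that the Lasserre hierarchy
solves no others~\cite{TZsdp}. In particular, both fail on linear equations over
a finite field. We show that lifting followed by cutting reaches the boundary and
does not cross it.

\subsection*{Contributions}

Our main result, Theorem~\ref{thm:main}, says that the following are equivalent
for every valued constraint language $\Gamma$ of finite size:
(i)~a constant number of rounds of split cuts on a constant level of the Lasserre
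hierarchy solves $\Gamma$;
(ii)~one round of Gomory cuts on an explicit level of the Sherali-Adams hierarchy
solves $\Gamma$;
(iii)~the support clone of $\Gamma$ contains a cyclic operation.
Thus one standard convex relaxation handles every language on the tractable side
of the dichotomy, and its failure on the other side is unconditional.

The implication from (iii) to (ii) is proved in Section~\ref{sec:suff}. It rests
on two deep results: a recent theorem of Zhuk on affine integer
relaxations~\cite{Zhuk26}, and the reduction of optimisation to feasibility by
Kolmogorov, Krokhin, and Rol\'inek~\cite{KKR}. Our contribution here is a short
argument which replaces an iterative algorithm by a single round of cuts. Each
deduction made by the algorithm becomes a Gomory cut of the \emph{original}
polytope, however many earlier deductions it depends on.

The implication from (i) to (iii) is the main technical contribution. It is
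proved in Sections~\ref{sec:nec} and~\ref{sec:gap}, without either of those two
results. If (iii) fails, then level $k$ of the Lasserre hierarchy needs
$n/2^{O(k)}$ rounds of Gomory cuts and $\Omega_k(n/\log n)$ rounds of split cuts.
The hard instances are built from random constraints, each asking that a linear
equation hold modulo~$2$ or modulo~$3$. We choose the modulus of each constraint
at random and consider the resulting local distributions. We then show that the
expectation of an integer linear form in the lifted variables can be raised by a
fixed amount through conditioning, unless it lies in both $\Z[1/2]$ and
$\Z[1/3]$. In the latter case it is an integer, and rounding has no effect on it.

\subsection*{Related work}

Linear lower bounds on the number of rounds of cuts in the \emph{original} space
are known for Gomory cuts~\cite{CCH,BGHMP} and for split cuts~\cite{DD}. Like
those proofs, ours exhibits a family of points that protect one another from
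cuts. The parity instances used in~\cite{BGHMP,DD} cannot serve here, since after
lifting they are refuted in one round.

For cuts in the \emph{lifted} space, Beame, Huynh, and Pitassi~\cite{BHP} and
G\"o\"os and Pitassi~\cite{GP} obtained lower bounds from multiparty
communication complexity. These arguments bound the cost of finding a violated
clause, and they need clauses that are wider than the level. Once the level
reaches the arity, the number of violated constraints in any subset is a linear
form in the lifted variables, and binary search finds one. This is the situation
for a fixed language, and we are not aware of earlier rank lower bounds in it.

The closest results for fixed languages concern algorithms that solve the
Sherali-Adams equations over the integers, such as cohomological
consistency~\cite{OC}. Lower bounds against them, at linear levels, are known for
various NP-hard languages~\cite{LP,CN,CGP}. They do not address iterated cuts.
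The idea of obtaining integrality from two coprime moduli appears in the work of
Berkholz and Grohe~\cite{BG} and of Lichter and Pago~\cite{LP}. For a fixed
choice of moduli, our local distributions are the standard ones for sparse linear
systems~\cite{Grigoriev,Schoenebeck,BGMT}.

\section{Preliminaries}

\subsection{Valued CSPs}

Fix a finite domain $D$ with $|D|\ge2$. A \emph{language} $\Gamma$ is a finite set
of functions $\phi\colon D^j\to\mathbb{Q}\cup\{\infty\}$. We write $r$ for their
largest arity, and $\feas(\phi)$ for the set of tuples on which $\phi$ is finite.
A language is \emph{crisp} if its values lie in $\{0,\infty\}$ and
\emph{finite-valued} if they lie in $\mathbb{Q}$.

An instance $I$ of $\VCSP(\Gamma)$ consists of a non-empty finite set $V$ of
variables and an objective $\sum_i\phi_i(\tup{x}_i)$, where $\phi_i\in\Gamma$ and
the \emph{scope} $\tup{x}_i$ is a tuple of variables. Terms may be repeated. An
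assignment $V\to D$ is \emph{satisfying} if its cost is finite. The least cost of
an assignment is $\opt(I)$.

\subsection{Fractional Polymorphisms}

An operation $f\colon D^q\to D$ is a \emph{polymorphism} of $\Gamma$ if, applied
coordinatewise, it preserves $\feas(\phi)$ for all $\phi\in\Gamma$. A
\emph{fractional polymorphism} is a probability distribution $\omega$ on $q$-ary
polymorphisms such that
\[
\E_{f\sim\omega}\,\phi(f(\tup{x}_1,\dots,\tup{x}_q))\le
\frac1q\sum_{j=1}^q\phi(\tup{x}_j)
\qquad(\phi\in\Gamma,\ \tup{x}_1,\dots,\tup{x}_q\in\feas(\phi)).
\]
The \emph{support clone} $\supp(\Gamma)$ consists of the operations that have
positive probability in some fractional polymorphism. It contains the projections
and is closed under composition~\cite[Lemma~2.8]{TZ}. An operation of arity
$q\ge2$ is \emph{cyclic} if $f(x_1,\dots,x_q)=f(x_2,\dots,x_q,x_1)$ identically.
We do not require idempotency.

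\begin{lemma}[{\cite[Lemma~2.9]{TZ}}]\label{lem:killing}
If a $q$-ary polymorphism $f$ of $\Gamma$ is not in $\supp(\Gamma)$, then some
satisfiable instance of $\VCSP(\Gamma)$ has optimal assignments
$\sigma_1,\dots,\sigma_q$ for which $f(\sigma_1,\dots,\sigma_q)$ is not optimal.
\end{lemma}

We allow the arguments of an operation to be indexed by any finite set. For
$f\colon D^X\to D$ and $\pi\colon X\to Y$, define $f^\pi\colon D^Y\to D$ by
$f^\pi(y)=f(y\circ\pi)$. The following holds for every clone on a finite set.

\begin{theorem}[\cite{BK,BOP}]\label{thm:xi}
If $\supp(\Gamma)$ contains no cyclic operation, then one can assign to each
$f\colon D^X\to D$ in $\supp(\Gamma)$ an index $\xi(f)\in X$ so that
$\xi(f^\pi)=\pi(\xi(f))$ for all $f$ and $\pi$.
\end{theorem}

\subsection{Lifted Relaxations}

Let $k\ge r$. Level $k$ of the Sherali-Adams hierarchy has a coordinate
$\lambda(\sigma)$ for each assignment $\sigma$ to at most $k$ variables of $I$.
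The \emph{level-$k$ equations} are
\begin{align*}
\lambda(\emptyset)&=1,\\
\textstyle\sum_{a\in D}\lambda(\sigma\cup\{v\mapsto a\})&=\lambda(\sigma)
&&\text{if $\sigma$ assigns fewer than $k$ variables, not including $v$},\\
\lambda(\sigma)&=0&&\text{if $\sigma$ gives some term of $I$ infinite cost}.
\end{align*}
Their non-negative solutions form a polytope $P_k(I)$, whose integer points are
the satisfying assignments. A point of $P_k(I)$ gives a distribution on each
scope, and its \emph{value} is the sum of the expected costs of the terms.

We read $\lambda(\sigma\cup\tau)$ as $0$ when $\sigma$ and $\tau$ conflict. The
Lasserre relaxation $L_k(I)$ consists of those $\lambda\in P_k(I)$ for which the
matrix $(\lambda(\sigma\cup\tau))_{\sigma,\tau}$, indexed by assignments to at
most $k/2$ variables, is positive semidefinite.

The \emph{basic LP} (BLP) asks only for a distribution on $D$ for each variable
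and a distribution on $\feas(\phi_i)$ for each term, with matching one-variable
marginals. Each point of $P_k(I)$ yields a BLP solution of the same value.

\subsection{Two Tractability Theorems}

\begin{theorem}[Kolmogorov, Krokhin, and Rol\'inek~\cite{KKR}]\label{thm:kkr}
Let $\supp(\Gamma)$ contain a cyclic operation, and let $I$ be an instance of
$\VCSP(\Gamma)$. Suppose that a BLP solution gives $v\mapsto a$ positive
probability only if some satisfying assignment maps $v$ to $a$. Then its value is
at least $\opt(I)$.
\end{theorem}

The hypothesis in~\cite{KKR} is a fractional polymorphism supported on cyclic
operations. This is equivalent to ours; see~\cite{KO} and~\cite[Section~7]{BSL}.

Lists $D_v\subseteq D$ for the variables of a crisp instance are \emph{arc
consistent} if every label in the list of a variable extends, within the lists,
to a satisfying tuple of each constraint containing that variable.

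\begin{theorem}[{Zhuk~\cite[Theorem~1.1]{Zhuk26}}]\label{thm:zhuk}
Let $\ell\ge1$. Let $J$ be an instance over a crisp language that has at most
$2\ell+1$ labels, arity at most $r$, and a cyclic polymorphism. Suppose that
non-empty lists $(D_u)$ have the following property. For every variable $w$ and
every $b\in D_w$ there are
\begin{itemize}
\item arc consistent lists $D'_u\subseteq D_u$ with $D'_w=\{b\}$, and
\item an integer solution of the level-$r\ell$ equations of $J$ that vanishes on
all partial assignments leaving the lists $(D'_u)$.
\end{itemize}
Then $J$ is satisfiable.
\end{theorem}

Zhuk states this as the correctness of the algorithm
$\mathrm{Singl}(\mathrm{AC}+\mathrm{AIP}^\ell)$ for languages with a weak
near-unanimity polymorphism, of which a cyclic one is a special case. His level
$\ell$ counts constraints as well as variables, so a solution of our
level-$r\ell$ equations gives a solution of his. Under the hypothesis above, the
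algorithm never deletes a label of any $D_u$, and hence accepts.

\section{The Power of Gomory Cuts}\label{sec:power}

\subsection{Closures and Rank}

For a compact convex set $Q\subseteq\R^N$, define
\begin{align*}
\CG(Q)&=\{\lambda\in Q: c\cdot\lambda\le\lfloor b\rfloor
\text{ whenever $c\in\Z^N$ and $c\cdot\mu\le b$ for all $\mu\in Q$}\},\\
\Split(Q)&=\bigcap_{c\in\Z^N,\ b\in\Z}
\operatorname{conv}\{\lambda\in Q: c\cdot\lambda\notin(b,b+1)\}.
\end{align*}
These are the results of one round of Gomory cuts and of split cuts. Both
operators are monotone in $Q$ and keep its integer points, and
$\Split(Q)\subseteq\CG(Q)\subseteq Q$. We write $\CG^t$ and $\Split^t$ for their
iterates, and call $t$ the \emph{rank}. We always apply them in the full
coordinate space of $P_k(I)$.

\begin{definition}
A relaxation, such as $\CG^t(P_k)$ or $\Split^t(L_k)$, \emph{solves} $\Gamma$ if
its minimum value equals $\opt(I)$ for every instance $I$ of $\VCSP(\Gamma)$. The
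minimum over the empty set is $\infty$.
\end{definition}

\subsection{A Characterisation of Bounded Rank}

Put $k_\Gamma=r\lfloor|D|/2\rfloor+2$.

\begin{theorem}[Main]\label{thm:main}
For every language $\Gamma$, the following are equivalent.
\begin{enumerate}[(i)]
\item $\Split^t(L_k)$ solves $\Gamma$ for some $k$ and $t$.
\item $\CG(P_{k_\Gamma})$ solves $\Gamma$.
\item $\supp(\Gamma)$ contains a cyclic operation.
\end{enumerate}
\end{theorem}

We deduce it from two stronger statements, proved in Sections~\ref{sec:suff}
and~\ref{sec:nec}.

\begin{theorem}\label{thm:suff}
If $\supp(\Gamma)$ contains a cyclic operation, then $\CG(P_{k_\Gamma})$ solves
$\Gamma$. Moreover, given $I$, one can find in polynomial time a set of Gomory
cuts of $P_{k_\Gamma}(I)$ whose addition raises the minimum value to $\opt(I)$.
\end{theorem}

\begin{theorem}\label{thm:nec}
There are constants $\varepsilon>0$ and $\varepsilon_k>0$, $k\ge1$, with the
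following property. Suppose that $\supp(\Gamma)$ contains no cyclic operation.
Then, for all large $n$, there are an instance $I_n$ of $\VCSP(\Gamma)$ with
$O(n)$ variables and terms, and a rational $\theta_n$, such that
$\opt(I_n)\ge\theta_n+\Omega(n)$ and, for all $k\ge r$ and $t\ge1$,
\begin{enumerate}[(a)]
\item $\CG^t(L_k(I_n))$ has a point of value $\theta_n$ if
$t\le\varepsilon n/2^{72k}$;
\item $\Split^t(L_k(I_n))$ has a point of value $\theta_n$ if
$t\le\varepsilon_k n/\log n$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The set $\Split(L_k(I))$ lies in $\CG(P_k(I))$ and contains all satisfying
assignments, so (ii) implies (i). Theorem~\ref{thm:nec}(b) shows that (i) implies
(iii), and Theorem~\ref{thm:suff} shows that (iii) implies (ii).
\end{proof}

\subsection{Algorithmic and Complexity Consequences}

Optimising over the Gomory closure of a polytope is NP-hard in
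general~\cite{Eisenbrand}, so the second part of Theorem~\ref{thm:suff} does not
follow from the first. The algorithm behind it alternates linear programming with
solving linear equations over $\Z$. It needs to know nothing about $\Gamma$
except $r$ and $|D|$.

Recall from~\cite{TZ} that $\supp(\Gamma)$ satisfies the \emph{bounded width
condition} if, in each arity $q\ge3$, it has an operation $f$ for which
$f(x,\dots,x,y,x,\dots,x)$ does not depend on the position of $y$. Together with
\cite[Theorem~3.3]{TZ}, our results leave only three possible behaviours.

\begin{corollary}
The number of rounds of Gomory cuts needed to solve $\Gamma$ at any sufficiently
large constant level of the Sherali-Adams hierarchy is
\begin{itemize}
\item zero, if $\supp(\Gamma)$ satisfies the bounded width condition;
\item one, if it does not but contains a cyclic operation;
\item $\Omega(n)$ on some instances of size $O(n)$, otherwise.
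\end{itemize}
\end{corollary}

For finite-valued languages every assignment is satisfying. Hence
Theorems~\ref{thm:main} and~\ref{thm:kkr} show that cuts give no new exactly
solvable cases.

\begin{corollary}
If some $\Split^t(L_k)$ solves a finite-valued language, then so does the BLP.
\end{corollary}

For a crisp language, $\theta_n=0$ and $I_n$ is unsatisfiable. Theorem~\ref{thm:nec}
is then a lower bound on refutations. It applies, for instance, to $3$-SAT and to
$3$-colouring.

\section{Sufficiency: Proof of Theorem~\ref{thm:suff}}\label{sec:suff}

Fix an instance $I$, and put $\ell=\lfloor|D|/2\rfloor$ and $k=r\ell+2$. The
\emph{support} of a non-empty convex subset of $P_k(I)$ is the set of partial
assignments whose coordinate is positive somewhere on it. By convexity, it is the
support of a single point.

\begin{definition}
The support $\cS$ of a point of $P_k(I)$ is \emph{stable} if, for every
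$\sigma\in\cS$, the level-$k$ equations have an integer solution $z$ that
vanishes outside $\cS$ and has $z(\sigma)=1$.
\end{definition}

\begin{lemma}\label{lem:cut}
If a support $\cS$ is not stable, then one can find in polynomial time a
$\sigma\in\cS$ and a Gomory cut of $P_k(I)$ with the following property. Every
$\lambda\in P_k(I)$ that vanishes outside $\cS$ and satisfies the cut has
$\lambda(\sigma)=0$.
\end{lemma}

\begin{proof}
Write the level-$k$ equations as $Az=b$. For some $\sigma\in\cS$, the system
\[
Az=b,\qquad z(\tau)=0\quad(\tau\notin\cS),\qquad z(\sigma)=1
\]
has no integer solution. By the integer Farkas
lemma~\cite[Corollary~4.1a]{Schrijver}, there are rational multipliers $y$,
$\alpha_\tau$, and $\gamma$ such that
\[
c=A^{\mathsf T}y+\sum_{\tau\notin\cS}\alpha_\tau e_\tau+\gamma e_\sigma
\ \text{ is integral},\qquad \beta=y\cdot b+\gamma\notin\Z,
\]
where $e_\tau$ denotes a unit vector. Both $\sigma$ and the multipliers can be
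found in polynomial time using the Hermite normal
form~\cite[Chapter~5]{Schrijver}.

The two displayed properties persist if we negate all multipliers, or add
integers to $\gamma$ and the $\alpha_\tau$. Write $\{\cdot\}$ for the fractional
part. If $\{\gamma\}>\{\beta\}$, then $\{-\gamma\}<\{-\beta\}$. We may therefore
assume that $0\le\gamma\le\{\beta\}$ and that all $\alpha_\tau\le0$. On $P_k(I)$
we then have
\[
c\cdot\lambda=\beta+\sum_{\tau\notin\cS}\alpha_\tau\lambda(\tau)
-\gamma(1-\lambda(\sigma))\le\beta,
\]
so $c\cdot\lambda\le\lfloor\beta\rfloor$ is a Gomory cut. If $\lambda$ vanishes
outside $\cS$, the cut reads $\gamma(1-\lambda(\sigma))\ge\{\beta\}$. Since
$\{\beta\}>0$ and $\gamma\le\{\beta\}$, this forces $\lambda(\sigma)=0$.
\end{proof}

Now assume that $\supp(\Gamma)$ contains a cyclic operation $f$. We pass to a
core in the usual way. Choose a unary $g\in\supp(\Gamma)$ whose image $D_0$ is as
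small as possible. The restriction $f'$ of $g\circ f$ to $D_0$ is cyclic. By
minimality, $x\mapsto f'(x,\dots,x)$ permutes $D_0$. Composing $f'$ with a
suitable power of this permutation gives an idempotent cyclic operation on $D_0$.
It preserves all singletons and the restrictions to $D_0$ of all relations
$\feas(\phi)$.

\begin{lemma}\label{lem:extend}
Let $\cS$ be stable, let $\{v\mapsto a\}\in\cS$, and let $h\colon D\to D_0$ be a
unary polymorphism of $\Gamma$. Then some satisfying assignment of $I$ maps $v$
to $h(a)$.
\end{lemma}

\begin{proof}
Let $J$ be the crisp instance on $D_0$ whose solutions are the satisfying
assignments $V\to D_0$ of $I$ that map $v$ to $h(a)$. Its constraints are the
restricted feasibility relations and one singleton, so its language has a cyclic
polymorphism. We apply Theorem~\ref{thm:zhuk} to the lists
\[
D_u=\{h(b):\{v\mapsto a,\,u\mapsto b\}\in\cS\}.
\]
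Being a support, $\cS$ is closed under restriction, and each of its members
extends within $\cS$ to any larger set of at most $k$ variables. In particular,
the lists are non-empty.

Given $\tau=\{v\mapsto a,\,w\mapsto b\}\in\cS$, put
$D'_u=\{h(e):\tau\cup\{u\mapsto e\}\in\cS\}$. Then $D'_u\subseteq D_u$,
$D'_v=\{h(a)\}$, and $D'_w=\{h(b)\}$. These lists are arc consistent, because
$k\ge r+2$ and $h$ preserves feasibility. Let $z$ be an integer solution that
vanishes outside $\cS$ and has $z(\tau)=1$. For assignments $\sigma'$ to at most
$r\ell$ variables, define
\[
z'(\sigma')=\sum_{\sigma:\ h\circ\sigma=\sigma'}z(\tau\cup\sigma).
\]
Then $z'(\emptyset)=1$, and $z'$ inherits the marginal equations from $z$. If
$z'(\sigma')\ne0$, then $\sigma'=h\circ\sigma$ with $\tau\cup\sigma\in\cS$. Such a
$\sigma'$ stays in the lists $(D'_u)$ and violates no constraint of $J$. Hence
$J$ is satisfiable.
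\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:suff}]
We first show that every $\lambda\in P_k(I)$ that vanishes outside a stable
support has value at least $\opt(I)$.

Take a unary fractional polymorphism in which $g$ has positive probability. Apply
independent samples from it one after another, stopping once $g$ has been
applied. The composite $h$ is a random polymorphism with image in $D_0$. The cost
of any feasible tuple is a bounded supermartingale during this process, so
$\E\,\phi(h(\tup{x}))\le\phi(\tup{x})$ for $\tup{x}\in\feas(\phi)$. Applying $h$
to the local distributions of $\lambda$ therefore gives a BLP solution of no
greater value. By Lemma~\ref{lem:extend}, this solution meets the hypothesis of
Theorem~\ref{thm:kkr}, which proves the claim.

Now start with $Q=P_k(I)$. While $Q$ is non-empty and its support is not stable,
add the cut from Lemma~\ref{lem:cut}. The support can be computed by linear
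programming, and it shrinks at every step. Each cut is a Gomory cut of $P_k(I)$
itself, and its size is polynomial in that of $P_k(I)$. The process thus runs in
polynomial time and ends with $Q\supseteq\CG(P_k(I))$. Both sets contain all
satisfying assignments, and by the claim neither has a point of value below
$\opt(I)$.
\end{proof}

\section{Necessity: Proof of Theorem~\ref{thm:nec}}\label{sec:nec}

We first state a lower bound for one constraint system, in a form that is
unaffected by local changes of variables. We then encode that system in $\Gamma$.

The system has variables $u_1,\dots,u_n\in\Z_6$. A constraint $C$ is given by a
$7$-element scope $N(C)\subseteq[n]$ and an element $b_C\in\Z_6$. It requires that
\begin{equation}\label{eq:constraint}
\sum_{i\in N(C)}u_i\equiv b_C
\end{equation}
hold modulo $2$ or modulo $3$. Let $R_C\subseteq\Z_6^{N(C)}$ be its set of
satisfying tuples, so that $|R_C|=4\cdot6^6$.

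A \emph{$K$-local function} is a formal sum of functions on $\Z_6^n$, each
depending on at most $K$ variables. It is \emph{integral} if every summand is
integer-valued. A \emph{pseudo-distribution of degree $B$} is a consistent family
of probability distributions on $\Z_6^S$, one for each $S\subseteq[n]$ with
$|S|\le B$, with two properties. First, every constraint with scope inside $S$
holds with probability one. Second, $\E h^2\ge0$ for every real $(B/3)$-local
$h$. Here and below, expectations are taken term by term.

\begin{theorem}\label{thm:gap}
There are constants $\varepsilon>0$ and $C_K$, $K\ge1$, such that for all large
$n$ there is a system of $m=144n$ constraints of the above form with the
following properties.
\begin{enumerate}[(a)]
\item No assignment satisfies more than $3m/4$ of the constraints.
\item Let $\Phi=(\Phi_1,\dots,\Phi_N)$ be a tuple of integral $K$-local
functions. Let $Q\subseteq\R^N$ be a compact convex set that contains $\E\Phi$
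for every pseudo-distribution of degree $\varepsilon n$. Then one of these points
$\E\Phi$ lies in $\CG^t(Q)$ whenever $15K\cdot576^K\,t\le\varepsilon n$, and in
$\Split^t(Q)$ whenever $C_K\,t\log n\le\varepsilon n$.
\end{enumerate}
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:gap} is proved in Section~\ref{sec:gap}. The encoding is the
usual one by tables of operations (cf.~\cite{BBKO}), with the following gadget.
Note that an assignment to the variable set $D^q$ is a $q$-ary operation.

\begin{lemma}\label{lem:gadget}
For every $q$ there are an instance $J$ of $\VCSP(\Gamma)$ with variable set
$D^q$ and rationals $\theta$ and $\nu>0$ such that every projection has cost
$\theta$, every operation has cost at least $\theta-\nu$, and every operation
outside $\supp(\Gamma)$ has cost at least $\theta+7\nu$.
\end{lemma}

\begin{proof}
For each $\phi\in\Gamma$ and each matrix with $q$ rows, all in $\feas(\phi)$,
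apply $\phi$ to the columns of the matrix. Call the sum of these terms $J_0$. Its
satisfying assignments are the polymorphisms. By symmetry, all projections have
the same finite cost $\theta_0$. Choose $\nu>0$ so that no operation costs less
than $\theta_0-\nu$.

For each $q$-ary polymorphism $f\notin\supp(\Gamma)$, take an instance and
assignments $\sigma_1,\dots,\sigma_q$ as in Lemma~\ref{lem:killing}. Replace each
variable $v$ by $(\sigma_1(v),\dots,\sigma_q(v))\in D^q$. In the resulting
instance $J_f$, all projections are optimal and $f$ is not. Let $J$ be the sum of
$J_0$ and sufficiently many copies of each $J_f$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nec}]
Take the system from Theorem~\ref{thm:gap} and the gadget for $q=4\cdot6^6$. For
each constraint $C$, let $J_C$ be a copy of $J$ whose variables are the functions
$z\colon R_C\to D$. We name the variable $z$ of $J_C$ as follows:
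\begin{itemize}
\item $d$, if $z$ is constant with value $d$;
\item $(i,y)$, if $z(u)=y(u_i)$ for some $i\in N(C)$ and non-constant
$y\colon\Z_6\to D$;
\item $(C,z)$, otherwise.
\end{itemize}
This is unambiguous, since $R_C$ projects onto $\Z_6^2$ on any two coordinates.
Let $I_n$ be the sum of the $J_C$, with variables of the same name identified,
and put $\theta_n=m\theta$.

\emph{The optimum.} An assignment to $I_n$ gives an operation
$f_C\colon D^{R_C}\to D$ for each $C$. For $i\in N(C)$, let
$\pi_i\colon R_C\to\Z_6$ be the coordinate map. Because of the identifications,
$f_i=f_C^{\pi_i}$ does not depend on $C$. If $f_C\in\supp(\Gamma)$, then also
$f_i\in\supp(\Gamma)$. With $\xi$ from Theorem~\ref{thm:xi}, put $u_i=\xi(f_i)$
where this is defined, and $u_i=0$ elsewhere. Whenever $f_C\in\supp(\Gamma)$, we
have $u_{N(C)}=\xi(f_C)\in R_C$. By Theorem~\ref{thm:gap}(a), at least $m/4$ of
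the $f_C$ lie outside $\supp(\Gamma)$. Hence
\[
\opt(I_n)\ge m\theta+\tfrac m4\cdot7\nu-\tfrac{3m}4\cdot\nu=\theta_n+m\nu.
\]

\emph{The relaxation.} The name of a variable of $I_n$ describes a function
$\Z_6^n\to D$ of at most seven coordinates. For a name $(C,z)$, we extend $z$
arbitrarily outside $R_C$. For an assignment $\sigma$ to at most $k$ variables of
$I_n$, let $\Phi_\sigma(u)$ be $1$ if their functions take the values prescribed
by $\sigma$ at $u$, and $0$ otherwise. Each $\Phi_\sigma$ is integral and
$K$-local, with $K=7k$. The bounds on $t$ ensure that $3K\le\varepsilon n$,
provided that $\varepsilon_k$ is small.

Consider any pseudo-distribution of degree $\varepsilon n$, and let
$\lambda=\E\Phi$. Consistency gives the marginal equations, and $\E h^2\ge0$
gives the semidefinite constraint. For each $C$ we have $u_{N(C)}\in R_C$ with
probability one. The variables of $J_C$ then take the values of the projection
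$z\mapsto z(u_{N(C)})$, which has cost $\theta$. Therefore $\lambda\in L_k(I_n)$
and its value is $\theta_n$.

Now apply Theorem~\ref{thm:gap}(b) with $Q=L_k(I_n)$, noting that
$15K\cdot576^K\le2^{72k}$.
\end{proof}

\section{Gap Instances: Proof of Theorem~\ref{thm:gap}}\label{sec:gap}

\subsection{The Instance and its Closed Sets}

A constraint is \emph{inside} $T\subseteq[n]$ if its scope is contained in $T$.
Let $e(T)$ be the number of constraints inside $T$.

\begin{lemma}\label{lem:random}
There is $\kappa>0$ such that, for all large $n$, some system of $m=144n$
constraints satisfies Theorem~\ref{thm:gap}(a) and has $e(T)\le|T|/5$ whenever
$|T|\le\kappa n$.
\end{lemma}

\begin{proof}
Choose all scopes and all $b_C$ independently and uniformly. A fixed assignment
satisfies each constraint independently with probability $2/3$. By Hoeffding's
inequality, it satisfies more than $3m/4$ of them with probability at most
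$\mathrm{e}^{-m/72}=\mathrm{e}^{-2n}=o(6^{-n})$.

For $7\le i\le\kappa n$, put $j=\lfloor i/5\rfloor+1$. The probability that some
$i$-set has $j$ constraints inside it is at most
\[
\binom ni\binom mj\Big(\frac in\Big)^{7j}
\le\Big(\frac{\mathrm{e}n}i\Big)^{5j}\Big(\frac{720\,\mathrm{e}n}i\Big)^j
\Big(\frac in\Big)^{7j}=\Big(\frac{720\,\mathrm{e}^6\,i}n\Big)^j.
\]
If $720\,\mathrm{e}^6\kappa\le1/2$, the sum of these bounds over $i$ tends to
zero.
\end{proof}

Fix such a system. Put $\varepsilon=\kappa/20$, $B=\varepsilon n$, and
\[
\delta(T)=|T|-4e(T).
\]
For $|T|\le\kappa n$ we have $\delta(T)\ge|T|/5$. Call $T$ \emph{closed} if
$|T|\le\kappa n/2$ and $\delta(T')\ge\delta(T)$ for all $T'\supseteq T$ with
$|T'|\le\kappa n$. The empty set is closed.

\begin{lemma}\label{lem:closed}
Let $T$ be closed.
\begin{enumerate}[(a)]
\item If $\delta(T)+|S|\le2B$, then some closed $T'\supseteq T\cup S$ has
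$\delta(T')\le\delta(T)+|S|$.
\item Let $T'\supseteq T$ with $|T'|\le\kappa n$, and let $W$ be a set of
constraints inside $T'$ but not inside $T$. Then at least $|W|$ variables outside
$T$ occur in exactly one member of $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We have $|T\cup S|\le5\delta(T)+|S|\le\kappa n/2$. Let $T'$ minimise $\delta$
among the supersets of $T\cup S$ of size at most $\kappa n$. Then
$\delta(T')\le\delta(T\cup S)\le\delta(T)+|S|$, so $|T'|\le10B=\kappa n/2$. By
minimality, $T'$ is closed.

(b) Let $U$ be the set of variables outside $T$ that occur in $W$. From
$\delta(T\cup U)\ge\delta(T)$ we get $|U|\ge4|W|$. If $p$ of these variables
occur exactly once, then $p+2(|U|-p)\le7|W|$. Hence $p\ge|W|$.
\end{proof}

\subsection{Local Distributions}

A \emph{state} is a pair $\rho=(T,v)$, where $T$ is closed, $\delta(T)\le B$, and
$v\in\Z_6^T$ satisfies the constraints inside $T$. Its \emph{cost} is
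$\delta(\rho)=\delta(T)$. A state $(T',v')$ \emph{extends} $\rho$ if
$T'\supseteq T$ and $v'$ agrees with $v$ on $T$. A \emph{selector}
$s\in\{2,3\}^m$ chooses a modulus $s_C$ for each constraint.

Fix $\rho$ and $s$, and let $T'\supseteq T$ with $|T'|\le\kappa n$. Consider the
linear system on $\Z_6^{T'}$ that consists of $u_T=v$ and of
equation~\eqref{eq:constraint} modulo $s_C$ for each $C$ inside $T'$ but not
inside $T$.

Suppose that a variable outside $T$ occurs in only one equation $C$. Whatever the
values of the other variables, exactly $6/s_C$ of its values satisfy that
equation. Deleting the equation therefore changes neither the solvability of the
system nor the joint law of the other variables in a uniformly random solution.
We call this step \emph{peeling}. By Lemma~\ref{lem:closed}(b), all the equations
can be peeled, so the system is solvable.

For $|S|\le B$, define the law of $u_S$ under $(\rho,s)$ by taking a uniformly
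random solution on a closed set $T'\supseteq T\cup S$. This does not depend on
$T'$. Indeed, for two choices $T_1$ and $T_2$, Lemma~\ref{lem:closed}(b) lets us
peel the system on $T_1\cup T_2$ down to the system on either $T_i$, using only
variables outside $T_i$. We write $\E_{\rho,s}$ for expectation under these laws,
and $\E_\rho$ for its average over a uniformly random selector.

\begin{lemma}\label{lem:local}
Under $(\rho,s)$, the tuple $u_S$ is uniform on a coset of a subgroup of
$\Z_6^S$. For fixed $\rho$ and $S$, this coset depends on at most $|S|$
coordinates of $s$.
\end{lemma}

\begin{proof}
The solutions of the system form a coset, and so does their projection to $S$.
For the second claim, peel for as long as possible using variables outside
$T\cup S$. The order of peeling can be chosen independently of $s$. Let $W$ be
the set of equations that remain. Every variable outside $T$ that occurs exactly
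once in $W$ lies in $S$, so $|W|\le|S|$ by Lemma~\ref{lem:closed}(b). The law of
$u_S$ depends only on $s_W$.
\end{proof}

Next comes the positivity argument of Grigoriev and
Schoenebeck~\cite{Grigoriev,Schoenebeck}. Fix $(\rho,s)$ and $K$ with $3K\le B$.
By Lemma~\ref{lem:local}, a character of $\Z_6^n$ that depends on at most $B$
variables is either almost surely constant or has mean zero. Call two characters
$\chi,\chi'$, each depending on at most $K$ variables, \emph{equivalent} if
$\chi\overline{\chi'}$ is almost surely constant. This relation is transitive,
because any three such characters have a joint law. Let $\mathcal X$ be a set of
representatives of its classes. Its members are orthonormal.

Expand a real $K$-local function $h$ in characters, and replace each character by
the multiple of its representative that it equals almost surely. The result is
\begin{equation}\label{eq:fourier}
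\sum_{\chi\in\mathcal X}\E_{\rho,s}[h\overline\chi]\,\chi.
\end{equation}
It follows that
$\E_{\rho,s}h^2=\sum_{\chi\in\mathcal X}|\E_{\rho,s}[h\overline\chi]|^2\ge0$.
Thus every state $\rho$ gives a pseudo-distribution $\E_\rho$ of degree $B$.

\subsection{Conditioning}

From now on, fix $K$ with $15K\le B$, and put $\eta=576^{-K}$. A \emph{test} is
an event of the form
\[
A=\{u_S=a,\ s_W=s^0\},\qquad|S|\le K,\quad|W|\le2K.
\]
The tests with given $S$ and $W$ form a partition.

\begin{lemma}\label{lem:tower}
Let $\delta(\rho)+15K\le B$, and let $A$ be a test with $\Pr_\rho[A]>0$. There is
a probability distribution on the states $\rho'$ that extend $\rho$ and have cost
at most $\delta(\rho)+15K$ such that, for every $K$-local $h$, the conditional
expectation $\E_\rho[h\mid A]$ is the average of $\E_{\rho'}h$.
\end{lemma}

\begin{proof}
Let $\rho=(T,v)$. By Lemma~\ref{lem:closed}(a), there is a closed set $T'$ with
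$\delta(T')\le\delta(\rho)+15K$ that contains $T$, $S$, and the scopes of the
constraints in $W$. Sample $s$ and $u_{T'}$ under $\rho$, and put
$\rho'=(T',u_{T'})$. Given $s$ and $\rho'$, any $K$ variables have their law
under $(\rho',s)$. That law involves only the moduli of constraints not inside
$T'$. These moduli remain independent and uniform when we condition on $\rho'$
and $A$. So the law of $\rho'$ given $A$ is as required.
\end{proof}

The next lemma is the centre of the proof, and the reason for using two moduli.

\begin{lemma}\label{lem:key}
Let $c$ be an integral $K$-local function and let $\rho$ be a state. If
$F=\E_\rho c$ is not an integer, then some test $A$ has
\[
\Pr\nolimits_\rho[A]\ge\eta\qquad\text{and}\qquad\E_\rho[c\mid A]\ge F+\eta.
\]
\end{lemma}

\begin{proof}
Lemma~\ref{lem:local} bounds all denominators. The number $F$ is an integer
multiple of $6^{-K}2^{-K}$. For any test $A$, the probability $\Pr_\rho[A]$ is a
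multiple of $6^{-K}2^{-3K}$, and $\E_\rho[c\,1_A]$ is a multiple of
$6^{-2K}2^{-4K}=\eta$. Hence $\E_\rho[(c-F)1_A]\in\eta\Z$.

These numbers sum to zero over each partition into tests. If one of them is
non-zero, then one of them is at least $\eta$, and the corresponding test is as
required. Suppose instead that they all vanish. We show that $F\in\Z$.

For $|S|\le K$ and $a\in\Z_6^S$, consider the function
\[
G(s)=\E_{\rho,s}\big[(c-F)\,1_{u_S=a}\big]
\]
on $\{2,3\}^m$. By Lemma~\ref{lem:local}, it is a sum of functions of at most
$2K$ coordinates. By assumption, it is orthogonal to every function of at most
$2K$ coordinates. So $G(s)=0$ for \emph{every} selector $s$.

Take the selector $s$ that is $2$ everywhere. Let $\rho=(T,v)$, and write
$u_i=(x_i,y_i)\in\Z_2\times\Z_3$ for $i\notin T$. In each local law under
$(\rho,s)$, the $y_i$ are uniform and independent, both of each other and of $x$,
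while $x$ is uniform on an affine subspace over $\Z_2$. Substitute $u_T=v$ in $c$
and average each summand over $x$. This gives a function
\[
g\colon\Z_3^{[n]\setminus T}\to\Z[1/2]
\]
that is a sum of functions of at most $K$ coordinates. Summing the identities
$G(s)=0$ over the $\Z_2$-part of $a$ shows that $g-F$ is orthogonal, under the
uniform measure, to every function of at most $K$ coordinates. Hence $g=F$
identically, and $F\in\Z[1/2]$.

The same argument with the selector that is $3$ everywhere gives $F\in\Z[1/3]$.
Therefore $F\in\Z$.
\end{proof}

\subsection{Gomory Cuts}

Let $\Phi$ be as in Theorem~\ref{thm:gap}(b). Put $\lambda^\rho=\E_\rho\Phi$ and
\[
Q_d=\operatorname{conv}\{\lambda^\rho:\delta(\rho)\le d\}\qquad(0\le d\le B).
\]
For $c\in\Z^N$, the function $c\cdot\Phi$ is integral and $K$-local, and its
expectation under $\rho$ is $c\cdot\lambda^\rho$.

\begin{lemma}\label{lem:cg}
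If $d'=d+15K/\eta\le B$, then $Q_d\subseteq\CG(Q_{d'})$.
\end{lemma}

\begin{proof}
Let $\delta(\rho)\le d$, and let $c\cdot\lambda\le b$ be valid on $Q_{d'}$, with
$c\in\Z^N$. By Lemmas~\ref{lem:key} and~\ref{lem:tower}, from a state at which
$c\cdot\lambda$ is not an integer we can move to a state at which it is larger by
at least $\eta$. The cost grows by at most $15K$. Starting from $\rho$, at most
$1/\eta$ such moves lead to a state $\rho'$ with
$c\cdot\lambda^{\rho'}\ge\lceil c\cdot\lambda^\rho\rceil$. Since
$\lambda^{\rho'}\in Q_{d'}$, we get $\lceil c\cdot\lambda^\rho\rceil\le b$, and
so $c\cdot\lambda^\rho\le\lfloor b\rfloor$.
\end{proof}

\subsection{Split Cuts}

For split cuts we must move $c\cdot\lambda$ while keeping a second linear
function, with arbitrary real coefficients, positive. We first bound how large
such a function can become.

\begin{lemma}\label{lem:growth}
Let $h$ be a real $K$-local function with $|\E_\rho[h\,1_A]|\le M$ for all tests
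$A$. Then $|\E_{\rho'}h|\le n^{4K}M$ for every state $\rho'$ that extends $\rho$.
\end{lemma}

\begin{proof}
Let $\chi$ be a character that depends on at most $K$ variables. By
Lemma~\ref{lem:local}, the function $s\mapsto\E_{\rho,s}[h\overline\chi]$ has
Fourier degree at most $2K$ on the cube $\{2,3\}^m$. Each of its Fourier
coefficients is a combination, with coefficients of modulus one, of at most
$6^K2^{2K}$ numbers $\E_\rho[h\,1_A]$. Hence
\[
|\E_{\rho,s}[h\overline\chi]|\le(m+1)^{2K}\,24^K M\qquad\text{for all }s.
\]

Let $\rho'=(T',v')$ and fix $s$. The moduli of the constraints inside $T'$ do not
affect $\E_{\rho',s}$, so we may choose them so that $v'$ satisfies the
corresponding equations. Then $(\rho',s)$ is obtained from $(\rho,s)$ by
conditioning on an event of positive probability. The almost sure identities used
to derive~\eqref{eq:fourier} thus remain true under $(\rho',s)$. As
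$|\mathcal X|\le(6n)^K$ and $n$ is large,
\[
|\E_{\rho',s}h|\le(6n)^K(m+1)^{2K}\,24^K M\le n^{4K}M.
\]
Now average over $s$.
\end{proof}

\begin{lemma}\label{lem:split}
There is a constant $C_K\ge 15K$ such that $Q_d\subseteq\Split(Q_{d'})$ whenever
$d'=d+C_K\log n\le B$.
\end{lemma}

\begin{proof}
Put
\[
J=2/\eta,\qquad p=\eta^J/2,\qquad L=15KJ,\qquad
i^*=\left\lceil\frac{4K\log n}{\log(1+p)}\right\rceil,
\]
and choose $C_K$ so that $(i^*+1)L\le C_K\log n$.

Suppose that the lemma fails. Then there are a state $\rho$ of cost at most $d$,
a vector $c\in\Z^N$, and an integer $b$, such that $\lambda^\rho$ is not in the
convex hull of the part of $Q_{d'}$ outside the strip $b<c\cdot\lambda<b+1$. By
separation, there is an affine function $h$ with $h(\lambda^\rho)>0$ such that
\begin{equation}\label{eq:strip}
\text{every $\lambda\in Q_{d'}$ with $h(\lambda)>0$ lies in the strip.}
\end{equation}

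\emph{Step 1: a state at which $h$ is nearly maximal.}
For $0\le i\le i^*$, let $M_i>0$ be the maximum of $h(\lambda^{\rho'})$ over the
states $\rho'$ that extend $\rho$ and have cost at most $d+(i+1)L$. By
Lemma~\ref{lem:tower}, $\E_\rho[h(\Phi)1_A]\le M_0\Pr_\rho[A]$ for every test
$A$. Over a partition into tests these numbers have positive sum, so each of them
is also at least $-M_0$. Lemma~\ref{lem:growth} gives $M_{i^*}\le n^{4K}M_0$.
Hence $M_{i+1}\le(1+p)M_i$ for some $i<i^*$.

Let $\rho^*$ attain $M_i$. Let $Q^*\subseteq Q_{d'}$ be the convex hull of the
points over which $M_{i+1}$ is taken. Call $y\in Q^*$ a \emph{part of weight $w$}
if $\lambda^{\rho^*}=wy+(1-w)y'$ for some $y'\in Q^*$. If $w\ge p$, then
\[
w\,h(y)\ge M_i-(1-p)(1+p)M_i>0.
\]
So $h$ is positive on every part of weight at least $p$.

\emph{Step 2: leaving the strip.}
We construct points $y_0,\dots,y_J$, starting with $y_0=\lambda^{\rho^*}$. The
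point $y_j$ will be a part of weight $\eta^j$. It will be the average of
$\lambda^{\rho'}$ over a distribution $\mu_j$ on states that extend $\rho^*$ and
have cost at most $\delta(\rho^*)+15Kj$.

Let $j<J$, and call a state $\rho'$ \emph{integral} if
$c\cdot\lambda^{\rho'}\in\Z$. The integral states have $\mu_j$-probability less
than $1/2$. Otherwise their average would be a part of weight at least
$\eta^j/2\ge p$. Then $h$ would be positive at one of them, contrary
to~\eqref{eq:strip}.

Keep the integral states. Replace each other state $\rho'$ by the distribution
that Lemma~\ref{lem:tower} associates with the test $A$ given by
Lemma~\ref{lem:key}. This defines $\mu_{j+1}$ and $y_{j+1}$. Since
$\Pr_{\rho'}[A]\ge\eta$, we can write $\lambda^{\rho'}$ as
$\eta\,\E_{\rho'}[\Phi\mid A]+(1-\eta)y'$ with $y'\in Q^*$. It follows that
$y_{j+1}$ is a part of weight $\eta^{j+1}$. Moreover,
$c\cdot y_{j+1}\ge c\cdot y_j+\eta/2$.

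We conclude that $c\cdot y_J\ge c\cdot y_0+1$. But $y_0$ and $y_J$ are parts of
weight at least $p$, so by~\eqref{eq:strip} both lie in an open strip of width
one. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Part (a) is in Lemma~\ref{lem:random}. For (b), take the point given by the empty
state, which lies in $Q_0$. The case $t=0$ is immediate. For $t\ge1$, either
bound on $t$ implies $15K\le B$. Every state gives a pseudo-distribution of
degree $B=\varepsilon n$, so $Q_B\subseteq Q$. Apply Lemma~\ref{lem:cg} or
Lemma~\ref{lem:split} $t$ times, and use the monotonicity of the closures.
\end{proof}

\section{Conclusions}

Lifting alone solves the valued constraint languages of bounded width. Lifting
followed by one round of Gomory cuts solves all languages on the tractable side
of the dichotomy. Semidefinite constraints, split cuts, and any constant number
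of further rounds solve no other language.

Two quantitative questions remain. Our bound for Gomory cuts gives nothing beyond
level $O(\log n)$, because the gain in Lemma~\ref{lem:key} is exponentially small
in the level. We do not know whether it extends to polynomial or linear levels.
We also do not know whether the factor $\log n$ in the bound for split cuts can
be removed.

\end{document}
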